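# The Adams differentials on the Kervaire classes have unbounded length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hill, Hopkins and Ravenel proved that the Kervaire class $h_j^2$ supports a nonzero Adams differential for $j\ge 7$. We prove that this differential has length greater than $\frac12(j-\log_2 j)-2$. This disproves the Uniform Doomsday Conjecture of Burklund and Xu. The result follows from two structure theorems for the cohomology of the Steenrod algebra, proved at all primes. First, after $Sq^0$ is inverted, the cohomology is finite-dimensional in each internal degree. Second, $Sq^0$ stabilizes in a linear range.

## 1. Introduction

The quadratic functions of Hopkins and Singer [HS] descend from the quadratic refinement of the intersection form of a framed manifold. Its Arf invariant is the Kervaire invariant. Browder [Br] showed that this invariant can be nonzero only in dimensions $2^{j+1}-2$. It is nonzero there exactly when $h_j^2$ survives the Adams spectral sequence
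$$E_2^{s,t}=\operatorname{Ext}^{s,t}_{\mathcal A}(\mathbb F_2,\mathbb F_2),\qquad d_r:E_r^{s,t}\to E_r^{s+r,t+r-1}.$$
The class survives for $j\le6$, the last case being due to Lin, Wang and Xu [LWX]. It dies for $j\ge7$ [HHR].

The proof in [HHR] does not say how it dies. For the Hopf invariant there is a single formula, $d_2(h_j)=h_0h_{j-1}^2$ [A]. Burklund and Xu proved $d_4(h_j^3)=h_0^3g_{j-2}$ for $j\ge6$. They proposed the following strengthening of Minami's New Doomsday Conjecture [Mi], which predicts that only finitely many members of a $Sq^0$-family survive.

**Uniform Doomsday Conjecture** [BX]. *Let $\{a_j\}$ be a family of nonzero classes with $a_{j+1}=Sq^0a_j$. Then there are an $r\ge2$, a class $c$ and a $Sq^0$-family $\{a'_j\}$ such that $d_r(a_j)=c\,a'_j\neq0$ for $j\gg0$.*

May [Ma] has recently speculated on an inductive proof of the Hill–Hopkins–Ravenel theorem using differentials of one fixed length. The best previous bound for general $j$ is that $d_r(h_j^2)=0$ for $r\le4$ [BX].

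### Results

Fix a prime $p$ and put $k=\mathbb F_p$. For $p=2$ let $b_j=h_j^2$. For odd $p$ let $b_j\in\operatorname{Ext}_{\mathcal A}^{2,\,2(p-1)p^{j+1}}$ be the odd-primary Kervaire class.

**Theorem A.** *If $j\ge p(r+2)+\log_p r$, then $d_r(b_j)=0$. In fact the target group is already zero on the $E_2$-page.*

So at $p=2$, for $j\ge7$, the nonzero differential on $h_j^2$ has length greater than $\frac12(j-\log_2j)-2$. **The Uniform Doomsday Conjecture is therefore false, and no family of Adams differentials of bounded length accounts for the Hill–Hopkins–Ravenel theorem.**

For $p\ge5$, Ravenel [R1] proved that $b_j$ dies for $j\ge1$, using Adams–Novikov differentials of the fixed length $2p-1$. By Theorem A, the corresponding Adams differentials have unbounded length.

Let $\mathcal P_*=k[\xi_1,\xi_2,\dots]$, with $\Delta\xi_n=\sum\xi_{n-i}^{p^i}\otimes\xi_i$ and $|\xi_n|=p^n-1$. Put
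$$H^{s,t}=\operatorname{Ext}_{\mathcal P_*}^{s,t}(k,k).$$
For $p=2$ this is the Adams $E_2$-page. For odd $p$ it is a summand of $\operatorname{Ext}_{\mathcal A}^{s,2t}$. Frobenius induces a map $F:H^{s,t}\to H^{s,pt}$, which is $Sq^0$ when $p=2$. For $t\ge1$ put
$$X^{s,t}=\operatorname{colim}\big(H^{s,t}\xrightarrow{F}H^{s,pt}\xrightarrow{F}\cdots\big).$$

**Theorem B (finiteness).** *For each $t\ge1$, the vector space $\bigoplus_sX^{s,t}$ is finite-dimensional. It is zero unless $t=(p-1)d$ for an integer $d$, and then $X^{s,t}=0$ for $s>pd(pd^2+d+1)$. Moreover,*
$$X^{s,p-1}=\begin{cases}k&s=1,2,\\0&\text{otherwise.}\end{cases}$$

**Theorem C (stabilization).** *The map $H^{s,p^jt}\to X^{s,t}$ is bijective for $j\ge ps$. If $j>ps$ and $|v|<2^{\,j-ps-1}$, multiplication gives an isomorphism*
$$\bigoplus_i H^{i,v}\otimes X^{s-i,t}\;\cong\;H^{s,\,p^jt+v}.$$

At $p=2$, in this range, the two theorems give
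$$\operatorname{Ext}_{\mathcal A}^{s,\,2^j+v}=h_j\operatorname{Ext}_{\mathcal A}^{s-1,v}\;\oplus\;h_{j-1}^2\operatorname{Ext}_{\mathcal A}^{s-2,v}.$$
Thus, for fixed $n\ge3$, the stem $2^j-n$ is empty below Adams filtration $(\frac12-o(1))j$.

The failure of the conjecture is not special to the Kervaire classes.

**Corollary D.** *Let $p=2$, suppose $X^{*,t}\ne0$, and let $s$ be its top degree. Let $\{a_j\}$ be a $Sq^0$-family representing a nonzero element of $X^{s,t}$. For every $r$, the class $a_j$ survives to a nonzero element of $E_r$ for all large $j$. Such families occur in arbitrarily high filtration.*

The groups $X^{s,t}$ at $p=2$ were studied by Palmieri [P], who also determined the kernel of $Sq^0$ for $s\le4$. For $s\le5$ they can be read from the calculations of Lin [L] and Chen [C]. I know of no earlier finiteness theorem covering all $s$. The first sentence of Theorem C proves Hưng's conjecture [H] that $Sq^0$ is eventually an isomorphism. The second is related to Davis's theorem [D] that any given nonzero class has nonzero product with $h_j$ for large $j$.

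We do not identify the differential on $h_j^2$, and we do not decide the New Doomsday Conjecture.

### Method

We express $X^{*,t}$ as the cohomology of an infinite triangular group with coefficients in a polynomial ring in which certain variables are inverted. Without the inversions, the cohomology is finite and can be computed (§3). The main point is that the inversions change nothing (§4). Section 5 proves Theorem C independently, and §6 deduces the results on differentials.

The construction is modelled on the compactified Coxeter varieties of Deligne and Lusztig [DL]. The key vanishing statement was suggested by Lusztig's work on the Tits building [Lu]. No results from these two works are used.

## 2. Preliminaries

Modules over affine group schemes are rational. Their cohomology is computed by the cobar complex and commutes with filtered colimits. A module is *acyclic* if all its cohomology vanishes, including $H^0$. We use Shapiro's lemma, the tensor identity and the Hochschild–Serre spectral sequence as in [J, Part I]. The Frobenius twist is written $V^{(1)}$, and $S(V)$ is the symmetric algebra.

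A *functor* means a homogeneous strict polynomial functor over $k$ [FS], extended to infinite-dimensional spaces by filtered colimits. Degree zero is allowed. We use the following standard facts.

* Functors have finite length.
* A functor of degree $c>0$ embeds in a finite sum of copies of $S^c(-\otimes k^c)$.
* A simple $GL_n$-module whose weights have nonnegative entries is $T(k^n)$ for some functor $T$.
* If $T$ is simple and $\mathfrak{gl}(V)$ acts trivially on $T(V)$ for all $V$, then $T$ is a Frobenius twist. Indeed, its highest weight is divisible by $p$.

Let $K$ have basis $e_1,e_2,\dots$. Put $K_a=\langle e_1,\dots,e_a\rangle$ and $L_a=K_a/K_{a-1}$. Let $B_N\subset GL(K_N)$ be the upper triangular group, and let $B=\varprojlim B_N$. A weight $\nu=\sum\nu_a\epsilon_a$ defines a character $L^\nu=\bigotimes L_a^{\nu_a}$.

The cohomology of a $B$-module is the weight-zero part of its cohomology over the unipotent radical. The coordinate $g_{ab}$ of that radical, for $a<b$, has weight $\epsilon_b-\epsilon_a$. The normalized cobar complex therefore shows the following.

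**(W)** If $E$ is a $B_N$-module, then $H^*(B;E)=H^*(B_N;E)$. The space $H^*(B;L^\nu)$ is finite-dimensional and vanishes above degree $-\sum a\nu_a$. It is zero if $\sum\nu_a\ne0$, or the first nonzero entry of $\nu$ is negative, or the last nonzero entry is positive.

Write $I_n=R\operatorname{Ind}_{B_n}^{GL_n}$. Kempf's theorem and the cohomology of $\mathcal O(e)$ and $\Omega^i(i)$ on $\mathbb P^{n-1}$ give the following, in every characteristic.

**(I)** We have $I_nL_n^e=S^eK_n$ for $e\ge0$. The functor $I_n$ kills $L_n^{-e}$ and $L_1^{e}$ for $0<e<n$. It also kills $\bigwedge^iK_{n-1}$ for $i>0$.

**(T)** Let $P\supset B_N$ be parabolic and let $E$ be a $P$-module. Then $H^*(P;E)=H^*(B_N;E)$. If $R\operatorname{Ind}_{B_N}^PE'=0$, then $E\otimes E'$ is acyclic. Induction to $P$ can be computed in its Levi factor.

**Lemma 2.1.** *Let $\nu\in\mathbb Z^n$. If $\nu_a>-a$ for all $a$ and $\sum\nu_a<0$, then $I_nL^\nu=0$.*

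*Proof.* Call a complex *polynomial* if all weights of its cohomology have nonnegative entries. Scalars act on $I_nL^\nu$ with weight $\sum\nu_a$. So it suffices to show that $I_nL^\nu$ is polynomial whenever $\nu_a>-a$ for all $a$.

We use induction on $n$, the case $n=1$ being clear. Let $P$ be the stabilizer of $K_{n-1}$. Inducing first to $P$, we are reduced to showing that
$$R\operatorname{Ind}_P^{GL_n}\big(T(K_{n-1})\otimes L_n^e\big)$$
is polynomial for every functor $T$ and every $e>-n$. This holds with $T(K_n)$ in place of $T(K_{n-1})$, by (I) and the tensor identity. The quotient $T(K_n)/T(K_{n-1})$ has a finite filtration with quotients $T_i(K_{n-1})\otimes L_n^i$, where $i>0$ and $\deg T_i=\deg T-i$. Induction on $\deg T$ finishes the proof. ∎

## 3. A model for the groups $X^{s,t}$

Consider linear maps $x:K\to K^{(1)}$ such that $x(K_a)\subset K_{a+1}^{(1)}$ for all $a$. The group $B$ acts on them by $x\mapsto g^{(1)}xg^{-1}$. Write $x(e_a)=\sum_{b\le a+1}x_{ba}e_b^{(1)}$, and let $\mathfrak m$ be the $B$-module spanned by the coordinates $x_{ba}$.

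The coordinate $x_{ba}$ has weight $\epsilon_a-p\epsilon_b$. Its translates involve only the $x_{b'a'}$ with $b'\ge b$ and $a'\le a$. Hence the $x_{ba}$ with $b>\beta$ span a submodule $\mathfrak m^{>\beta}$, and each
$$u_a=x_{a+1,a}$$
spans a submodule. Put
$$R=S(\mathfrak m),\qquad R'=S(\mathfrak m^{>1}).$$
Let $R_\infty$ and $R'_\infty$ be obtained from these rings by inverting all the $u_a$.

**Lemma 3.1.** $X^{s,t}\cong H^s(B;R'_\infty\otimes L_1^t)$.

*Proof.* The ring $R'_\infty$ is the union of the coordinate rings of the varieties $Y_N$ of invertible upper triangular maps
$$y:K_{N-1}\to(K_N/K_1)^{(1)}.$$
An element $g\in B_N$ acts by $y\mapsto(g'')^{(1)}y(g')^{-1}$. Here $g'$ and $g''$ are its upper left and lower right blocks of size $N-1$.

We apply Lang's argument. Frobenius has zero differential, so every orbit map has surjective differential. Thus all geometric orbits are open. Since $Y_N$ is connected, $Y_N=B_N/G_N$, where $G_N$ is the stabilizer of the identity matrix.

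The equations of $G_N$ are $g_{ab}=g_{a+1,b+1}^p$. The entries $\xi_n=g_{N-n,N}$, for $0\le n<N$, are therefore coordinates on $G_N$, with $\xi_0$ invertible. They satisfy $\Delta\xi_n=\sum\xi_{n-i}^{p^i}\otimes\xi_i$, and $L_1$ restricts to the character $\xi_0^{p^{N-1}}$. Since $Y_N$ is affine, Shapiro's lemma gives
$$H^s(B_N;\mathcal O(Y_N)\otimes L_1^t)=H^s(G_N;L_1^t)=\operatorname{Ext}^{s,\,p^{N-1}t}_{k[\xi_1,\dots,\xi_{N-1}]}(k,k).$$
The transition map sends $\xi_n$ to $\xi_n^p$. The colimit over $N$ is $X^{s,t}$. ∎

Let $\mathfrak n$ be $\mathfrak m$ or some $\mathfrak m^{>\beta}$. Write $\mathfrak n_N$ for its subquotient with basis the $x_{ba}\in\mathfrak n$ with $a,b\le N$. This is a $B_N$-module.

**Lemma 3.2.** *Let $\mathfrak n$ be $\mathfrak m$ or $\mathfrak m^{>1}$. Let $E=T(K)\otimes L_1^t$, with $\deg T=c$. Then $S(\mathfrak n)\otimes E$ is acyclic unless $c+t=(p-1)d$ for an integer $d\ge0$. In that case, for every $N\ge pd^2+d+1$,*
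$$H^*(B;S(\mathfrak n)\otimes E)\cong H^*\big(B_N;S^d(\mathfrak n_N)\otimes T(K_N)\otimes L_1^t\big).$$

*Proof.* The entries of any weight of $S^d(\mathfrak n)\otimes E$ sum to $c+t-(p-1)d$. By (W), only the stated $d$ contributes.

Put $\beta_i=1+i(pd+1)$ for $0\le i\le d$. Let $V_0,\dots,V_{d+1}$ be the successive quotients of
$$\mathfrak n\supset\mathfrak m^{>\beta_0}\supset\dots\supset\mathfrak m^{>\beta_d}\supset0.$$
The kernel of $S^d\mathfrak n\to S^d(\mathfrak n/\mathfrak m^{>\beta_d})$ has a finite filtration with quotients $\bigotimes_l S^{d_l}V_l$, where $\sum d_l=d$ and $d_{d+1}>0$. We claim that each of these becomes acyclic after tensoring with $E$.

There is an $i$ with $1\le i\le d$ and $d_i=0$. Put $\beta=\beta_{i-1}$ and
$$E'=E\otimes\bigotimes_{l<i}S^{d_l}V_l,\qquad E''=\bigotimes_{l>i}S^{d_l}V_l.$$
Every weight $\nu$ of $E''$ has three properties:

* it is supported in positions $\ge\beta+pd+1$;
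* its entries are $\ge-pd$;
* the sum of its entries is negative.

Since $E''$ is a union of finite-dimensional submodules, it suffices to show that $E'\otimes L^\nu$ is acyclic for each such $\nu$.

Take $n$ beyond the support of $\nu$. Let $E'_n\subset E'$ be the span of the weight spaces supported in $[1,n]$. Let $P\subset GL_n$ be the stabilizer of $K_1,\dots,K_\beta$. The module $\mathfrak m_n/\mathfrak m_n^{>\beta}$ is the quotient of $K_n\otimes K_\beta^{(1)*}$ by a $B_\beta$-submodule of $K_\beta\otimes K_\beta^{(1)*}$. So it is a $P$-module, and its filtration by the index $b$ is $P$-stable. It follows that $E'_n$ is a $P$-module.

Lemma 2.1, applied to $GL(K_n/K_\beta)$, gives $R\operatorname{Ind}_{B_n}^PL^\nu=0$. So $E'_n\otimes L^\nu$ is acyclic by (T). Passing to the colimit over $n$ proves the claim.

We may therefore replace $\mathfrak n$ by $\mathfrak n/\mathfrak m^{>\beta_d}$. The same argument, with $n=N$, lets us replace $\mathfrak n_N$ by $\mathfrak n_N/\mathfrak m_N^{>\beta_d}$. Since $N\ge\beta_d$, there is an inclusion
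$$S^d(\mathfrak n_N/\mathfrak m_N^{>\beta_d})\otimes T(K_N)\otimes L_1^t\;\subset\;S^d(\mathfrak n/\mathfrak m^{>\beta_d})\otimes E.$$
Every weight of the quotient has positive last nonzero entry. The quotient is acyclic by (W). ∎

The next result is an analogue of Betley's vanishing theorem for general linear groups [Be]. Its proof discards a locus of high codimension, as in Totaro's approximation of classifying spaces [To].

**Proposition 3.3.** *If $\deg T=c>0$, then $R\otimes T(K)$ is acyclic.*

*Proof.* Fix $s$. By Lemma 3.2, it suffices to show that $H^s(B_N;S(\mathfrak m_N)\otimes T(K_N))=0$ for large $N$.

*Step 1: passing to $GL_N$.* Put $V=K_N\otimes K_N^{(1)*}$. Then $\mathfrak m_N=V/\mathfrak k$, where $\mathfrak k$ has a filtration with quotients $K_{b-2}\otimes L_b^{-p}$ for $3\le b\le N$. The Koszul complex $\bigwedge^*\mathfrak k\otimes S(V)$ resolves $S(\mathfrak m_N)$.

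For $i>0$, the module $\bigwedge^i\mathfrak k$ has a filtration with quotients
$$\bigotimes_b\Big(\textstyle\bigwedge^{i_b}K_{b-2}\otimes L_b^{-pi_b}\Big),\qquad\sum i_b=i.$$
Take the least $b$ with $i_b>0$. All factors other than $\bigwedge^{i_b}K_{b-2}$ are modules for the parabolic stabilizing $K_{b-1},K_b,\dots,K_N$. Induction to that parabolic kills the remaining factor, by (I). Hence (T) gives
$$H^s(B_N;S(\mathfrak m_N)\otimes T(K_N))=H^s(GL_N;S(V)\otimes T(K_N)).$$

The functor $T$ has a coresolution by finite sums of $S^c(-\otimes k^c)$. So it suffices to prove that, for this one functor and large $N$, the right side vanishes in all degrees $\le s$.

*Step 2: discarding a locus of high codimension.* Put $W=K_N^*$. Then $S(V)\otimes S(K_N\otimes k^c)$ is the coordinate ring of
$$Y=\{(f,w_1,\dots,w_c): f\in\operatorname{Hom}(W^{(1)},W),\ w_i\in W\}.$$
We need its part of degree $c$ for the action of $\mathbb G_m$ scaling the $w_i$.

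Choose $m$ with $p^m-p^{m-1}>c$, put $n=c(m+1)$, and take $N\ge n+s+1$. Define further vectors by $w_{i+c}=f(w_i^{(1)})$. Let $Y^\circ\subset Y$ be the open set where $w_1,\dots,w_n$ are independent.

Consider the locus where $w_1,\dots,w_{i-1}$ are independent and $w_i$ lies in their span. Such tuples form a variety of dimension $(i-1)N+i-1$. Prescribing the tuple imposes $iN$ independent affine-linear conditions on $Y$, since $f$ is prescribed only on independent vectors. So this locus has codimension at least $N-i+1$.

Thus $Y\setminus Y^\circ$ has codimension at least $s+2$. Since $Y$ is smooth, $H^0(Y^\circ,\mathcal O)=\mathcal O(Y)$ and $H^i(Y^\circ,\mathcal O)=0$ for $0<i\le s$.

The group $GL_N$ acts transitively on independent $n$-tuples. Let $\Gamma$ be the stabilizer of the first $n$ basis vectors of $W$, and let $Y_0$ be the fibre of $Y^\circ$ over this tuple. Then $Y_0$ is an affine space and $Y^\circ=GL_N\times^\Gamma Y_0$. Therefore
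$$H^i(GL_N;\mathcal O(Y))\cong H^i(\Gamma;\mathcal O(Y_0))\qquad(i\le s).$$

*Step 3: comparing degrees.* Put $\omega_i=p^{\lfloor(i-1)/c\rfloor}$ for $i\le n$, and $\omega_i=p^m$ for $i>n$. Scaling by $z\in\mathbb G_m$ multiplies $w_i$ by $z^{\omega_i}$ for $i\le n$. So the grading on $H^*(\Gamma;\mathcal O(Y_0))$ comes from combining this scaling with $\operatorname{diag}(z^{-\omega_i})\in GL(W)$.

The ring $\mathcal O(\Gamma)$ is generated by the entries $g_{il}$ with $l>n$, of degree $p^m-\omega_i$, and an inverse determinant of degree zero. The ring $\mathcal O(Y_0)$ is generated by the entries $f_{il}$ with $l>n-c$, of degree $p^{m+1}-\omega_i$. Each of these degrees is zero or exceeds $c$. The cobar complex is therefore zero in degree $c$. ∎

## 4. Inverting the $u_a$ changes nothing

Consider the following statement.

**$(\mathrm V_s)$** For every functor $T$, every $n\ge1$ and every $i\le s$,
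$$H^i(B;R\otimes T(K)\otimes L_1^{pn})=0.$$

**Lemma 4.1.** *Assume $(\mathrm V_s)$. Let $D$ be $R$ or $R'$, and let $E=T(K)\otimes L_1^t$. Then $H^i(B;(D_\infty/D)\otimes E)=0$ for $i\le s$.*

*Proof.* Put $D_a=D[u_1^{-1},\dots,u_a^{-1}]$. Filter $D_\infty/D$ by the submodules $D_a/D$, and filter $D_a/D_{a-1}$ by the order of the pole in $u_a$. These filtrations are increasing and exhaustive. So it suffices to treat the modules
$$M=(D_{a-1}/u_a)\otimes L_a^{-n}\otimes L_{a+1}^{pn}\otimes E\qquad(a,n\ge1).$$

Let $\bar K=\langle e_{a+1},e_{a+2},\dots\rangle$. Let $\bar B\subset B$ be the subgroup that preserves $\bar K$ and fixes $K_a$ pointwise. Shifting indices identifies $(\bar B,\bar K,L_{a+1})$ with $(B,K,L_1)$.

The only variable $x_{bl}$ with $l\le a<b$ is $u_a$. As $\bar B$-modules, the other variables are of three kinds.

* Those with $b,l\le a$ are invariant. They include all the inverted variables.
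* Those with $b\le a<l$ span finitely many copies of $\bar K$.
* Those with $b,l>a$ generate a copy $\bar R$ of $R$. This holds also for $D=R'$, because $a\ge1$.

The characters $L_1$ and $L_a$ are trivial on $\bar B$, and $T(K_a\oplus\bar K)$ is a sum of functors of $\bar K$. So, as a $\bar B$-module, $M$ is a direct sum of modules of the form
$$\bar R\otimes T'(\bar K)\otimes L_{a+1}^{pn}.\tag{1}$$

We have $B=J\rtimes\bar B$, where $J$ is the kernel of the action on $K/K_a$. As a $\bar B$-module,
$$\mathcal O(B/\bar B)=\mathcal O(J)=\mathcal O(B_a)\otimes S(\bar K^{\oplus a}),$$
with trivial action on the first factor. Hence $\mathcal O(J)^{\otimes q}\otimes M$ is also a sum of modules (1).

The Amitsur resolution $M\to\mathcal O(B/\bar B)^{\otimes(\bullet+1)}\otimes M$ and Shapiro's lemma give a first-quadrant spectral sequence
$$E_1^{q,i}=H^i(\bar B;\mathcal O(J)^{\otimes q}\otimes M)\Longrightarrow H^{q+i}(B;M).$$
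Its terms vanish for $i\le s$, by $(\mathrm V_s)$. ∎

**Theorem 4.2.** *Statement $(\mathrm V_s)$ holds for every $s$.*

*Proof.* Statement $(\mathrm V_{-1})$ is vacuous. Assume $(\mathrm V_{s-1})$, and let $E=T(K)\otimes L_1^{pn}$ with $n\ge1$. The inclusion $L_1^p\subset K^{(1)}$ gives a map
$$\iota:E\to\tilde E=T(K)\otimes(K^{(1)})^{\otimes n}.$$

That inclusion and the universal map $x$ together define a $B$-equivariant map
$$R\otimes(L_1^p\oplus K)\longrightarrow R\otimes K^{(1)}.$$
Its matrix is upper triangular with diagonal $1,u_1,u_2,\dots$. So it becomes an isomorphism over $R_\infty$. Thus $R_\infty\otimes L_1^p$ is an equivariant direct summand of $R_\infty\otimes K^{(1)}$, and $R_\infty\otimes\iota$ is split injective.

Consider the commutative square
$$\begin{array}{ccc}
H^s(B;R\otimes E)&\longrightarrow&H^s(B;R_\infty\otimes E)\\
\downarrow&&\downarrow\\
H^s(B;R\otimes\tilde E)&\longrightarrow&H^s(B;R_\infty\otimes\tilde E).
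\end{array}$$
The top map is injective, because $H^{s-1}(B;(R_\infty/R)\otimes E)=0$ by Lemma 4.1. The right map is injective by the splitting. The lower left group is zero by Proposition 3.3. So the upper left group is zero. ∎

### Proof of Theorem B

Lemma 3.1, Lemma 4.1 and Theorem 4.2 give $X^{s,t}\cong H^s(B;R'\otimes L_1^t)$. By Lemma 3.2 this is zero unless $t=(p-1)d$. In that case
$$X^{s,t}\cong H^s\big(B_N;S^d(\mathfrak m_N^{>1})\otimes L_1^t\big),\qquad N=pd^2+d+1.\tag{2}$$
The coefficient module is finite-dimensional, and its weights satisfy $-\sum a\nu_a\le pdN$. Finiteness and the degree bound now follow from (W).

Now let $t=p-1$, so that $d=1$ and $N=p+2$. Put $\bar K=K_N/K_1$. There is an exact sequence
$$0\to\bar{\mathfrak k}\to\bar K\otimes\bar K^{(1)*}\to\mathfrak m_N^{>1}/ku_1\to0,$$
where $\bar{\mathfrak k}$ has weights $\epsilon_a-p\epsilon_b$ with $2\le a\le b-2$. We show that the first two terms become acyclic after tensoring with $L_1^{p-1}$.

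Each weight of $\bar{\mathfrak k}\otimes L_1^{p-1}$ has entries $(1,0)$ in positions $(a,a+1)$. It is killed by induction to the corresponding minimal parabolic, by (I) with $n=2$.

The module $L_1^{p-1}\otimes\bar K\otimes\bar K^{(1)*}$ is the kernel of a surjection
$$L_1^{p-1}\otimes\bar K\otimes K_N^{(1)*}\longrightarrow L_1^{-1}\otimes\bar K.$$
The target is acyclic by (W). The source is the quotient of $L_1^{p-1}\otimes K_N\otimes K_N^{(1)*}$ by $L_1^p\otimes K_N^{(1)*}$. Both of these are acyclic by (I) and (T), since $p<N$.

So only the line $ku_1$ contributes to (2), and
$$X^{*,p-1}=H^*(B_2;L_1^p\otimes L_2^{-p}).$$
This is the part of $H^*(\mathbb G_a;k)$ of polynomial degree $p$. By the standard calculation [J, I.4.27], it has a basis of two elements: the $1$-cocycle $x^p$ and the $2$-cocycle $((x+y)^p-x^p-y^p)/p$. ∎

## 5. Stabilization

Let $Q$ have basis $q_0,q_1,\dots$. Let $G$ be the group scheme of invertible upper triangular matrices $(\gamma_{in})_{0\le i\le n}$ with $\gamma_{i+1,n+1}=\gamma_{in}^p$, acting on $Q$. Let $\chi$ be the character $\gamma_{00}$.

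The kernel of $\chi$ is $\operatorname{Spec}\mathcal P_*$, with $\gamma_{0n}$ the conjugate of $\xi_n$. For the diagonal torus $\mathbb G_m$, the vector $q_n$ has weight $p^n$ and $\xi_n$ has weight $p^n-1$. Put
$$H^{s,t}(M)=H^s(G;M\otimes\chi^{-t}),$$
so that $H^{s,t}(k)=H^{s,t}$.

Frobenius $F:G\to G$ is faithfully flat. Let $G_1$ be its kernel, and identify $G/G_1$ with $G$ through $F$. Note that $F^*\chi=\chi^p$ and $F^*Q=Q/kq_0$.

A *standard module of type $(c,a)$* is a module $M=T(Q)\otimes\chi^a$, with $T$ a given functor of degree $c$ and $a\in\mathbb Z$. Its weights are at least $a+c$. Call it *positive* if $a+c>0$. Let $\ell(a)$ be the least $e\ge0$ with $a<2^e$, and define the *size*
$$\|M\|=c+\ell(a).$$
Positive modules have size at least one.

**Lemma 5.1.** *Let $M$ be standard of type $(c,a)$.*

1. *The $G$-module $H^q(G_1;M)$ has a finite filtration with standard quotients $M'$, of types $(c',a')$, such that*
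$$p(a'+c')=a+c+(p-1)c',\qquad\|M'\|\le\|M\|+(p-1)q.$$
2. *If $M$ is positive and $T$ is simple, then $H^0(G_1;M)$ has a finite filtration with positive standard quotients of size less than $\|M\|$.*

*Proof.* (1) Write $Q=k\oplus V$, where $V=\langle q_1,q_2,\dots\rangle$. The group $G_1$ differs from the identity only in the first row, and
$$G_1=\mu_p\ltimes(\alpha_p\otimes V^*).$$
It is normal in the group of all upper triangular matrices. That larger group acts on $M$, and hence on $H^q(G_1;M)$.

The cobar complex of $\alpha_p\otimes V^*$ with coefficients in $T(k\oplus V)$ is a complex of sums of functors of $V$. Write its $q$-th cohomology as $\bigoplus T'_{c'}(V)$, with $\deg T'_{c'}=c'$.

The ring $H^*(\alpha_p\otimes V^*;k)$ is $S(V)$ for $p=2$, and $\bigwedge V\otimes S(V^{(1)})$ for odd $p$. Here $V$ lies in degree one and $V^{(1)}$ in degree two. Filtering $T(k\oplus V)$ by its degree in $V$, we find that only $c'\le c+(p-1)q$ can occur.

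The torus $\operatorname{diag}(z,1,1,\dots)$ acts on $T'_{c'}(V)\otimes\chi^a$ with weight $a+c-c'$. Taking $\mu_p$-invariants retains the terms with
$$a+c-c'=pa',\qquad a'\in\mathbb Z.$$
Filter by the weights of this torus. The unipotent part of the first row acts trivially on the quotients. As $G$-modules, these quotients are therefore
$$T'_{c'}(Q/kq_0)\otimes\chi^{pa'}=F^*\big(T'_{c'}(Q)\otimes\chi^{a'}\big).$$
This gives the filtration and the stated equation.

If $c'\ge c$, then $\ell(a')\le\ell(a)$, and the size bound follows. Suppose instead that $\delta=c-c'\ge1$, and put $e=\ell(a)$. Then $a+\delta<2^e+\delta\le2^{e+\delta}$, so $\ell(a')\le e+\delta-1$. Hence
$$c'<c\quad\Longrightarrow\quad\|M'\|<\|M\|.\tag{3}$$

(2) Suppose first that $T=T_1^{(1)}$; this includes the case $c=0$. Then $H^0(G_1;M)$ is zero or is $T_1(Q)\otimes\chi^{a/p}$. The latter is positive, of type $(c/p,a/p)$, and has smaller size.

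Otherwise, by (3), it suffices to show that $T'_c=0$ when $q=0$. This is the subfunctor of $T(V)\subset T(k\oplus V)$ fixed by $\alpha_p\otimes V^*$. If it is nonzero, it equals $T$, since $T$ is simple.

In that case, take $\phi\in V^*$ and work over $k[\varepsilon]/\varepsilon^2$. The two maps $(\varepsilon\phi,1)$ and $(0,1)$ from $V$ to $k\oplus V$ induce the same map on $T$. For $w\in V$, compose them with $(z,y)\mapsto zw+y$. This shows that $1+\varepsilon w\phi$ acts trivially on $T(V)$. Rank-one maps span $\mathfrak{gl}(V)$, so $T$ is a Frobenius twist. This is a contradiction. ∎

**Lemma 5.2.** *If $M$ is positive and $j\ge\|M\|+ps$, then $H^{s,p^jt}(M)=0$.*

*Proof.* We use induction on $j$, noting that the hypothesis forces $j\ge1$. We may assume that $T$ is simple. In the Hochschild–Serre spectral sequence, the terms of total degree $s$ are
$$H^{s-q,\,p^{j-1}t}\big(H^q(G_1;M)\big).$$
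Apply Lemma 5.1, using part (2) when $q=0$ and part (1) when $q>0$. The inner module is filtered by positive modules $M'$ with $\|M'\|\le\|M\|+pq-1$. Thus $\|M'\|+p(s-q)\le j-1$, and the term vanishes by induction. ∎

**Proposition 5.3.** *Let $M$ be standard of type $(c,a)$. Let $m\ge1$ satisfy $p^{m-1}>-(a+c)$, and let $j\ge m+\|M\|+ps$. Then $x\otimes y\mapsto x\cdot F^my$ is an isomorphism*
$$\bigoplus_iH^{i,0}(M)\otimes H^{s-i,\,p^{j-m}t}\;\cong\;H^{s,p^jt}(M).$$

*Proof.* Regard $F_*=R\Gamma(G_1;-)$ as an endofunctor of the bounded-below derived category of $G$-modules. Put $C=F_*^mM$. Then
$$H^{*,n}(C)=H^{*,p^mn}(M),$$
and under this identification $H^{*,*}$ acts on the right side through $F^m$.

Apply Lemma 5.1(1) a total of $m$ times. It shows that $C$ is obtained by finitely many extensions from objects of two kinds:

* complexes with no cohomology in degrees $\le s$;
* shifts $M'[-q]$ of standard modules, with $\|M'\|\le\|M\|+(p-1)q$.

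After $m-1$ steps, the types that occur satisfy $a'+c'\ge(a+c)/p^{m-1}>-1$, and so $a'+c'\ge0$. After the last step, the equation in Lemma 5.1(1) shows that each $M'$ is positive or has type $(0,0)$.

For a $G$-module $E$, the sum $E_{\le0}$ of the weight spaces of weight $\le0$ is a submodule. It depends exactly on $E$. So there is a triangle
$$C_{\le0}\to C\to C_{>0},$$
and $C_{>0}$ is built as above using only positive $M'$. For these,
$$\|M'\|+p(s-q)\le j-m.$$
Lemma 5.2 gives $H^{i,p^{j-m}t}(C_{>0})=0$ for $i\le s$. Also $H^{*,0}(C_{>0})=0$, since the cobar complex has only positive weights. In these degrees we may therefore replace $C$ by $C_{\le0}$.

The description of the types also shows that the cohomology of $C$ has no negative weights. So $C_{\le0}$ is quasi-isomorphic to its weight-zero quotient $Z$, which is a complex of trivial modules. Hence
$$H^{*,n}(C_{\le0})=H^*(Z)\otimes H^{*,n}.$$
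Taking $n=0$ identifies $H^*(Z)$ with $H^{*,0}(M)$. Taking $n=p^{j-m}t$ proves the proposition. ∎

### Proof of Theorem C

Take $M=k$ and $m=1$ in Proposition 5.3. It shows that $F:H^{s,p^{j-1}t}\to H^{s,p^jt}$ is bijective for $j>ps$. This proves the first assertion.

For the second, take $M=\chi^{-v}$, so that $H^{s,p^jt}(M)=H^{s,p^jt+v}$. If $v\ge0$, then $\|M\|=0$. Apply Proposition 5.3 with $m=j-ps$, and then the first assertion. If $v<0$, then $M$ is positive and has size less than $j-ps$. Both sides then vanish, by Lemma 5.2 and because $H^{*,v}=0$. ∎

## 6. Adams differentials

### Proof of Theorem A

Put $s=r+2$ and $m=j+1-ps$. The hypothesis says that $p^{m-1}\ge r$.

Let $p=2$. The target of $d_r(h_j^2)$ is a subquotient of $H^{r+2,\,2^{j+1}+r-1}$. By Theorems B and C, this group is
$$H^{r+1,\,r-1}\oplus H^{r,\,r-1}.$$
Both summands vanish, because $H^{i,v}=0$ for $i>v$.

Let $p$ be odd. The Cartan–Eilenberg spectral sequence for $\mathcal P_*\subset\mathcal A_*$ collapses [R2, 4.4.3]. Its coefficient ring is $S(Q)$, with $q_i$ of filtration one and internal degree $2p^i-1$. Thus
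$$\operatorname{Ext}_{\mathcal A}^{s,n}=\bigoplus_{\substack{0\le e\le s\\ e\equiv n\ (2)}}H^{s-e,\,(n+e)/2}(S^eQ).$$
The target of $d_r(b_j)$ has $n=2(p-1)p^{j+1}+r-1$. Its summands are
$$H^{s-e,\,p^{j+1}(p-1)}(M_e),\qquad M_e=S^eQ\otimes\chi^{-(r-1+e)/2}.$$
Here $\|M_e\|=e$ and $-(a+c)=(r-1-e)/2<p^{m-1}$. Also $j+1\ge m+e+p(s-e)$, so Proposition 5.3 applies. With Theorems B and C, it identifies this summand with the sum of the groups $H^{i,0}(M_e)$ for $i+e\in\{r,r+1\}$.

The normalized $i$-cochains with coefficients in $M_e$ have weight at least
$$i+e-\tfrac12(r-1+e)=\tfrac12(2i+e-r+1)>0.$$
So these groups vanish. ∎

### Proof of Corollary D

Index the family so that $a_j\in H^{s,2^jt}$, and fix $r\ge2$. For large $j$, Theorem C identifies the $E_2$-term in the target bidegree of $d_r(a_j)$ with
$$\bigoplus_iH^{i,r-1}\otimes X^{s+r-i,t}.$$
The first factor vanishes for $i\ge r$. The second vanishes for $i<r$, because $s$ is the top degree. A $d_r$ hitting $a_j$ would start in $H^{s-r,\,2^jt-r+1}$, which is also zero for large $j$ by Theorem C. This proves the first assertion.

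Finally, take $n>2s+5$ and $i$ large. Apply Theorem C in filtration $s+2$, with $j=n+i$ and $v=2^i$. It shows that $X^{s+2,\,2^nt+1}$ contains $X^{2,1}\otimes X^{s,t}\ne0$. So the top degrees are unbounded. ∎

## References

[A] J. F. Adams, *On the non-existence of elements of Hopf invariant one*, Ann. of Math. 72 (1960).

[Be] S. Betley, *Homology of Gl(R) with coefficients in a functor of finite degree*, J. Algebra 150 (1992).

[Br] W. Browder, *The Kervaire invariant of framed manifolds and its generalization*, Ann. of Math. 90 (1969).

[BX] R. Burklund and Z. Xu, *The Adams differentials on the classes $h_j^3$*, arXiv:2302.11869.

[C] T.-W. Chen, *Determination of $\operatorname{Ext}^{5,*}_{\mathcal A}(\mathbb Z/2,\mathbb Z/2)$*, Topology Appl. 158 (2011).

[D] D. M. Davis, *An infinite family in the cohomology of the Steenrod algebra*, J. Pure Appl. Algebra 21 (1981).

[DL] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

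[FS] E. Friedlander and A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).

[H] N. H. V. Hưng, *The cohomology of the Steenrod algebra and representations of the general linear groups*, Trans. Amer. Math. Soc. 357 (2005).

[HHR] M. A. Hill, M. J. Hopkins and D. C. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

[HS] M. J. Hopkins and I. M. Singer, *Quadratic functions in geometry, topology, and M-theory*, J. Differential Geom. 70 (2005).

[J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[L] W.-H. Lin, *$\operatorname{Ext}^{4,*}_{\mathcal A}(\mathbb Z/2,\mathbb Z/2)$ and $\operatorname{Ext}^{5,*}_{\mathcal A}(\mathbb Z/2,\mathbb Z/2)$*, Topology Appl. 155 (2008).

[LWX] W. Lin, G. Wang and Z. Xu, *On the last Kervaire invariant problem*, arXiv:2412.10879.

[Lu] G. Lusztig, *The Discrete Series of $GL_n$ over a Finite Field*, Ann. of Math. Studies 81, 1974.

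[Ma] J. P. May, *A brief note on the Hopf and Kervaire invariant one problems*, arXiv:2609.18942.

[Mi] N. Minami, *The Adams spectral sequence and the triple transfer*, Amer. J. Math. 117 (1995).

[P] J. H. Palmieri, *The Lambda algebra and $Sq^0$*, Geom. Topol. Monogr. 11 (2007).

[R1] D. C. Ravenel, *The non-existence of odd primary Arf invariant elements in stable homotopy*, Math. Proc. Cambridge Philos. Soc. 83 (1978).

[R2] D. C. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS Chelsea, 2004.

[To] B. Totaro, *The Chow ring of a classifying space*, Proc. Sympos. Pure Math. 67 (1999).
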